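\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{microtype}
\usepackage{xcolor}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red,urlcolor=red]{hyperref}
\floatname{algorithm}{Protocol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\DISJ}{\mathsf{DISJ}}
\newcommand{\INT}{\mathsf{INT}}
\newcommand{\bn}[1]{\|#1\|_{\br}}
\newcommand{\ket}[1]{|#1\rangle}

\title{A Tight Lower Bound for Sparse Set Disjointness\\ in Number-on-Forehead Communication}
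\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the randomized complexity of sparse set disjointness in the interactive Number-on-Forehead (NOF) model, for every constant number $k$ of players. Suppose that any $k-1$ of the $k$ sets have at most $s$ common elements, and that the universe has size at least $s^k$. Then $\Theta(s)$ bits are necessary and sufficient. The lower bound is $\Omega(s/k)$ for all $k$, and it comes with a strong direct product theorem. The previous bound was $\Omega(\sqrt s/(k2^k))$. Since $O(\sqrt s\log n)$ qubits suffice on a universe of size $n$, this gives a nearly quadratic quantum advantage for disjointness in the NOF model. We also show that three-party set disjointness has complexity $\widetilde\Theta(n^{1/3})$ under the hardest product distribution. This is the NOF counterpart of the theorem of Babai, Frankl, and Simon (FOCS 1986).

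The discrepancy method cannot prove the $\Omega(s/k)$ bound, because it applies to quantum protocols as well. We use a new inequality instead: one bit of classical NOF communication can shrink an $r\times\dots\times r$ box norm, on the better of its two branches, by a factor of at most $2^{1/r}$. The argument needs no regularity decomposition and works for any number of players.
\end{abstract}

\section{Introduction}\label{sec:intro}
How much communication does it take to decide whether several sets have a common element? For two players the answer is well understood. Babai, Frankl, and Simon~\cite{BFS86} showed that the complexity under product distributions is $\widetilde\Theta(\sqrt n)$, where $n$ is the size of the universe. The worst-case randomized complexity is $\Theta(n)$~\cite{KS92,Raz92}, and it is $\Theta(s)$ for sets of size $s$~\cite{HW07}. Quantum players save a square root~\cite{BCW98}.

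In the Number-on-Forehead (NOF) model of Chandra, Furst, and Lipton~\cite{CFL83}, there are $k$ sets and player $j$ sees all of them except the $j$-th. Lower bounds for disjointness in this model have consequences for proof complexity~\cite{BPS07}, distributed computing~\cite{DKO14}, and streaming~\cite{KMPV19}. For $k\ge3$, however, none of the three classical results above has been matched by a tight randomized bound.

\paragraph{The quantum barrier.}
The strongest randomized lower bound for $k$-party disjointness is Sherstov's $\Omega(\sqrt n/(k2^k))$~\cite{She14}. It is proved by the generalized discrepancy method, which also bounds quantum communication~\cite{LSS09}. Grover search therefore limits this method to roughly the square root of the number of candidate elements that a player sees. Any larger bound has to use a property that only classical protocols have.

\paragraph{Lower bounds that are specific to classical protocols.}
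Wang, Wu, and Yang~\cite{WWY26} recently found such a property. They used a regularity decomposition of cylinder intersections to separate quantum from randomized NOF communication exponentially. Their argument is for three players and for a partial function designed for the purpose. It loses a large polynomial factor, and their bound is $\widetilde\Omega(n^{1/32})$ on $n$-bit inputs.

\medskip
This suggests the following question.
\begin{quote}
\centering\itshape
Is there a method for classical NOF protocols that is sharp enough to give tight bounds for disjointness, with any number of players?
\end{quote}
We give such a method. It settles the sparse problem over a polynomial-size universe for every constant $k$. It also settles the three-party problem under product distributions, up to a logarithmic factor.

\subsection{Our contributions}
For sets $X_1,\ldots,X_k\subseteq[n]$, write
\[
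W=\bigcap_{l=1}^kX_l,\qquad W_j=\bigcap_{l\ne j}X_l .
\]
Player $j$ knows $W_j$. From that player's point of view, its elements are the candidates for membership in $W$.

\begin{definition}[Sparse set disjointness]\label{def:sparse}
Let $\DISJ_{n,k}(X_1,\ldots,X_k)$ be $1$ if $W=\emptyset$ and $0$ otherwise. The problem $\DISJ^s_{n,k}$ is to compute $\DISJ_{n,k}$ under the promise that $|W_j|\le s$ for every $j\in[k]$.
\end{definition}

For $k=2$ this is the usual problem for sets of size at most $s$. Our main result determines its complexity for every constant $k$.

\begin{theorem}[Randomized lower bound]\label{thm:main}
Let $k\ge2$, $s\ge1$, and $n\ge s^k$. Every bounded-error randomized NOF protocol for $\DISJ^s_{n,k}$ communicates $\Omega(s/k)$ bits, even under the additional promise $|W|\le1$. Conversely, $O(s)$ bits suffice. The implied constants are absolute.
\end{theorem}

The lower bound persists for many instances and exponentially small success probability.

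\begin{theorem}[Strong direct product]\label{thm:sdpt}
Let $k\ge2$, $s\ge4k$, and $n\ge s^k$. Suppose that a randomized NOF protocol of cost $c$ solves $m$ instances of $\DISJ^s_{n,k}$ simultaneously with probability at least $\sigma$, whenever each instance satisfies the promise and has $|W|\le1$. Then
\[
\sigma\le2^{\,kc/s-m/1280}.
\]
\end{theorem}

To compare with quantum protocols, let $\INT^s_{n,k}$ be the total function that equals $1$ exactly when $|W_1|\le s$ and $W\ne\emptyset$. On promised inputs it is the negation of $\DISJ^s_{n,k}$.

\begin{corollary}[Quantum advantage]\label{cor:quantum}
Let $2\le k=o(\log n/\log\log n)$ and $s=\lfloor n^{1/k}\rfloor$. The total function $\INT^s_{n,k}$ has quantum NOF complexity at most $s^{1/2+o(1)}$ and randomized NOF complexity at least $s^{1-o(1)}$.
\end{corollary}

Our hard inputs are independent random sets. For three players, no other product distribution is substantially harder. Let $D^\times_\epsilon(f)$ be the maximum, over product distributions of the $k$ inputs, of the cost of the best deterministic protocol with error at most $\epsilon$.

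\begin{theorem}[Product distributions]\label{thm:product}
For all $n\ge2$, $k\ge3$, and $0<\epsilon\le1/24$,
\[
\frac{n^{1/k}}{16k}\le D^\times_\epsilon(\DISJ_{n,k})\le O\!\left(k^2\epsilon^{-2}n^{1/3}\log n\right).
\]
In particular, $D^\times_{1/24}(\DISJ_{n,3})=\widetilde\Theta(n^{1/3})$.
\end{theorem}

For disjointness with no promise, we obtain a tradeoff among the players.

\begin{theorem}[Tradeoff]\label{thm:tradeoff}
There is an absolute constant $C$ with the following property. If a bounded-error randomized NOF protocol computes $\DISJ_{n,k}$ and player $j$ always sends at most $c_j$ bits, where $c_j\ge1$, then $\prod_{j=1}^kc_j\ge n/(Ck^2)^k$.
\end{theorem}

\paragraph{What remains open.}
We do not prove an $\Omega(n)$ lower bound on the total communication for $\DISJ_{n,k}$, and we do not improve Sherstov's bound for that problem. Theorem~\ref{thm:product} shows that an improvement for constant $k$ must use correlated inputs. For $k\ge4$, we also leave a gap between $n^{1/k}$ and $n^{1/3}$ under product distributions.

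\subsection{Related work}
Beame, Pitassi, Segerlind, and Wigderson~\cite{BPSW06} proved an $\Omega(n^{1/3})$ bound for three-party disjointness when the first player speaks only once. Polynomial bounds for general protocols were obtained by Lee and Shraibman~\cite{LS09} and by Chattopadhyay and Ada~\cite{CA08}, and were improved in~\cite{BH12,She16,She14}. Restricting the universe to $s$ elements turns the bound of~\cite{She14} into $\Omega(\sqrt s/(k2^k))$ for $\DISJ^s_{n,k}$. To our knowledge this was the best bound for the sparse problem. Rao and Yehudayoff~\cite{RY15} proved an $\Omega(n/4^k)$ bound for deterministic protocols. For two players under product distributions, see also~\cite{BGK15,HMST26}.

Our box norms are the $k$-dimensional version of the grid norms that Kelley, Lovett, and Meka~\cite{KLM24} brought to NOF communication. These were developed further in~\cite{KL25,WWY26}. Those papers decompose or cover a three-party cylinder intersection by structured pieces. We follow the protocol tree instead, one bit at a time, and this is what avoids a polynomial loss. The case $r=2$ of the norm underlies the discrepancy bound of Babai, Nisan, and Szegedy~\cite{BNS92}. The H\"older inequality that we use is standard; see~\cite{Gow07,Hat10,CL17}. A related counting problem for blow-ups of triangles was studied by Shapira and Yuster~\cite{SY10}.

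\subsection{Technical Overview}
Fix a product distribution. Sample $r$ independent values for each of the $k$ inputs and combine them in all possible ways. This gives an array with $r^k$ cells, each of which is an input to the problem. The box norm of a nonnegative function is the $r^k$-th root of the expected product of its values on the cells. We compare the number of cells with the number of distinct views that a player has of them, which is only $r^{k-1}$.

\paragraph{Step 1. Bound the effect of one bit.}
A bit sent by player $j$ is constant on each line of the array in direction $j$. It therefore has at most $2^{r^{k-1}}$ patterns on the array. By H\"older's inequality, no pattern contributes more than the larger of the two constant patterns. So one of the two branches retains the box norm up to a factor $2^{r^{k-1}/r^k}=2^{1/r}$.

\paragraph{Step 2. Bound the reward of a protocol.}
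Assign to each output $o$ a reward function $\psi_o\ge0$ with box norm at most $1$. Applying Step~1 along the protocol tree shows that a protocol of cost $c$ earns expected reward at most $2^{c/r}$. The players may interact in any order. Errors simply lower the reward, so they need no separate treatment.

\paragraph{Step 3. Compute the box norm of disjointness.}
Put each element in each set with probability $1/s$, on a universe of about $s^k$ elements, and take $r\approx s/k$. A typical element is then a common element in at most one cell. Hence all cells are disjoint only with probability $e^{-\Omega(r^k)}$, and the box norm of $\DISJ$ is bounded away from $1$.

\paragraph{Step 4. Deduce the lower bound.}
We can now pay $1$ for the answer ``intersecting'' and a constant larger than $1$ for a correct answer ``disjoint''. An accurate protocol earns $1+\Omega(1)$ in expectation. Step~2 gives $c=\Omega(r)$.

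\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $[n]=\{1,\ldots,n\}$, and $\log$ is the logarithm to base two. All input spaces are finite. We use the inequality $1+u\ge2^u$ for $0\le u\le1$.

\paragraph{Communication complexity.}
Let $\Omega=\Omega_1\times\dots\times\Omega_k$. A set $E\subseteq\Omega$ is a \emph{cylinder in direction $j$} if membership in $E$ does not depend on the $j$-th coordinate. A deterministic NOF protocol $\Pi$ is a binary tree. Each internal node is labeled by a player $j$ and a cylinder $E$ in direction $j$, and that player announces whether the input lies in $E$. Each leaf is labeled by an output. We write $\Pi(x)$ for the output on input $x$. The cost is the depth of the tree.

A randomized protocol is a distribution over deterministic protocols. It has bounded error if it is correct with probability at least $2/3$ on each promised input. In a quantum protocol the players have the same views and exchange qubits. No prior entanglement is used below.

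\paragraph{Box norms.}
Let $\pi=\pi_1\times\dots\times\pi_k$ be a product distribution on $\Omega$, and let $\br=(r_1,\ldots,r_k)$ be a tuple of positive integers. Put
\[
\mathcal A=[r_1]\times\dots\times[r_k],\qquad T=|\mathcal A|=r_1\cdots r_k .
\]
The elements of $\mathcal A$ are called \emph{cells}. Sample $x_{j,b}\sim\pi_j$ independently for all $j\in[k]$ and $b\in[r_j]$. For a cell $a$, put $x_a=(x_{1,a_1},\ldots,x_{k,a_k})\in\Omega$.

\begin{definition}[Box norm]
For $\psi:\Omega\to[0,\infty)$, define
\[
\bn\psi=\left(\E\prod_{a\in\mathcal A}\psi(x_a)\right)^{1/T}.
\]
\end{definition}

This quantity is monotone and homogeneous in $\psi$, and $\bn1=1$. It is also multiplicative over independent instances: if $\psi$ and $\psi'$ are defined on separate inputs, then $\bn{\psi\otimes\psi'}=\bn\psi\bn{\psi'}$.

\begin{claim}[H\"older inequality]\label{claim:holder}
For any nonnegative functions $(\psi_a)_{a\in\mathcal A}$ on $\Omega$,
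\[
\E\prod_{a\in\mathcal A}\psi_a(x_a)\le\prod_{a\in\mathcal A}\bn{\psi_a}.
\]
In particular, $\E_\pi[\psi]\le\bn\psi$ for every $\psi\ge0$.
\end{claim}

We include a proof in Appendix~\ref{app:proofs}.

\section{Quantum protocol}\label{sec:quantum}
The quantum upper bound is the distributed search of Buhrman, Cleve, and Wigderson~\cite{BCW98}, run over the candidates of player~1. We use the following form of Grover search~\cite{BBHT98}: among $s$ items, $O(\sqrt s)$ phase queries find a marked item with probability at least $2/3$, provided that one exists.

\begin{algorithm}[H]
\caption{Quantum protocol for $\INT^s_{n,k}$}\label{prot:quantum}
\begin{algorithmic}[1]
\State Player 1 computes $W_1$. If $|W_1|>s$, the output is $0$.
\State Player 1 lists $W_1$ as $i_1,\ldots,i_s$, padding with the symbol $0\notin[n]$.
\State Player 1 runs Grover search for an index $u\in[s]$ with $i_u\in X_1$. For each query, player 1 maps $\ket u\ket0$ to $\ket u\ket{i_u}$ and sends the second register to player 2. Player 2 applies $\ket i\mapsto(-1)^{\one[i\in X_1]}\ket i$ and returns the register, and player 1 erases it.
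\State If the search returns an index $u$, player 1 sends $i_u$ and player 2 outputs $\one[i_u\in X_1]$. Otherwise the output is $0$.
\end{algorithmic}
\end{algorithm}

Player 2 sees $X_1$, and $W=W_1\cap X_1$. Thus the protocol never errs on a $0$-input, and it errs with probability at most $1/3$ on a $1$-input. Its cost is $O(\sqrt s\log n)$ qubits.

\begin{proof}[Proof of Corollary~\ref{cor:quantum}]
The assumption on $k$ gives $\log s=\omega(\log\log n)$. Hence $\log n$ and $k$ are both $s^{o(1)}$. Protocol~\ref{prot:quantum} gives the quantum bound, and Theorem~\ref{thm:main} gives the randomized bound.
\end{proof}

\paragraph{Remark.}
The classical upper bound in Theorem~\ref{thm:main} also involves only two players. We have $W=W_1\cap W_2$, and players 1 and 2 know $W_1$ and $W_2$, respectively. H\aa stad and Wigderson~\cite{HW07} showed that disjointness of two sets of size at most $s$ can be decided with $O(s)$ bits using public coins, whatever the size of the universe.

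\section{Randomized lower bound}\label{sec:lower}
All our lower bounds come from the following general theorem. It bounds the expected reward of a protocol when the reward for each output has small box norm.

\begin{theorem}[Box-norm bound]\label{thm:box}
Let $\pi$ be a product distribution on $\Omega$, and let $\Pi$ be a deterministic NOF protocol with outputs in a set $\mathcal O$. Suppose that on every root-to-leaf path, the numbers $c_j$ of bits sent by the players satisfy $\sum_jc_j/r_j\le\kappa$. If the functions $\psi_o:\Omega\to[0,\infty)$ satisfy $\bn{\psi_o}\le1$ for all $o\in\mathcal O$, then
\[
\E_{x\sim\pi}\big[\psi_{\Pi(x)}(x)\big]\le2^\kappa .
\]
\end{theorem}

By averaging over the coins, the same inequality holds for randomized protocols. When all $r_j$ equal $r$ and the cost is $c$, we may take $\kappa=c/r$.

\medskip
We next describe the hard distribution. Given $p_1,\ldots,p_k\in(0,1)$, let $\pi$ place each $i\in[n]$ in $X_j$ independently with probability $p_j$. Put
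\[
q=p_1\cdots p_k,\qquad\lambda=nq=\E_\pi|W| .
\]

\begin{lemma}[Box norm of disjointness]\label{lem:disj}
If $\sum_j(r_j-1)p_j\le1$, then $\bn{\DISJ_{n,k}}\le e^{-\lambda/2}$.
\end{lemma}

Theorem~\ref{thm:box} is proved in Section~\ref{sec:box} and Lemma~\ref{lem:disj} in Section~\ref{sec:disj}. We first deduce the lower bounds from them. Under the hypothesis of Lemma~\ref{lem:disj}, the rewards
\begin{equation}\label{eq:rewards}
\psi_1=e^{\lambda/2}\cdot\DISJ_{n,k},\qquad\psi_0=1
\end{equation}
both have box norm at most $1$. On an input $x$, the correct output earns
\[
w(x)=\begin{cases}e^{\lambda/2},&\text{if }W=\emptyset,\\1,&\text{otherwise.}\end{cases}
\]

\begin{claim}\label{claim:reward}
Suppose that $q\le1/2$ and $\lambda\le1$. If $\pi(\mathcal G)\ge1-\lambda/24$, then $\E_\pi[w\one_{\mathcal G}]\ge2^{\lambda/16}$.
\end{claim}

\begin{proof}
Since $1-q\ge4^{-q}$ on $[0,1/2]$, we have $\Pr[W=\emptyset]=(1-q)^n\ge4^{-\lambda}\ge1/4$. Therefore
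\begin{align*}
\E_\pi[w\one_{\mathcal G}]
&=\pi(\mathcal G)+(e^{\lambda/2}-1)\,\pi(\mathcal G\cap\{W=\emptyset\})\\
&\ge1-\frac\lambda{24}+\frac\lambda2\left(\frac14-\frac1{24}\right)
=1+\frac\lambda{16}\ge2^{\lambda/16}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sdpt}]\leavevmode
\paragraph{Step 1. Choose the parameters.}
We use only the first $n_0=\lfloor s^k/40\rfloor$ elements of the universe. For every $j$, take
\[
p_j=\frac1s,\qquad r_j=r:=\left\lfloor\frac sk\right\rfloor+1 .
\]
Then $\sum_j(r_j-1)p_j\le1$ and $r\ge s/k$. Since $s^k\ge64$, the parameter $\lambda=n_0/s^k$ lies in $[1/80,1/40]$.

\paragraph{Step 2. Check the promise.}
Let $\mathcal G$ be the set of inputs with $|W|\le1$ and $|W_j|\le s$ for all $j$. A union bound over pairs of elements gives $\Pr[|W|\ge2]\le\lambda^2/2\le\lambda/80$. Each $|W_j|$ is binomial with mean $\lambda s$, so
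\[
\Pr[|W_j|\ge s]\le\binom{n_0}{s}s^{-(k-1)s}\le(e\lambda)^s\le10^{-s}.
\]
As $s\ge4k$, we have $k\,10^{-s}\le1/3200\le\lambda/40$. Hence $\pi(\mathcal G)\ge1-3\lambda/80\ge1-\lambda/24$.

\paragraph{Step 3. Compare the rewards.}
Draw the $m$ instances independently from $\pi$. This is a product distribution across the $k$ foreheads. For an output $o\in\{0,1\}^m$, use the reward $\psi_{o_1}\otimes\dots\otimes\psi_{o_m}$, with factors as in~\eqref{eq:rewards}. By multiplicativity its box norm is at most $1$.

On an input $(x^{(1)},\ldots,x^{(m)})\in\mathcal G^m$, the protocol is correct with probability at least $\sigma$, and it then earns $\prod_iw(x^{(i)})$. All other rewards are nonnegative. Theorem~\ref{thm:box} and Claim~\ref{claim:reward} give
\[
2^{kc/s}\ge2^{c/r}\ge\sigma\big(\E_\pi[w\one_{\mathcal G}]\big)^m\ge\sigma\,2^{\lambda m/16}\ge\sigma\,2^{m/1280}.\qedhere
\]
\end{proof}

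\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is the remark in Section~\ref{sec:quantum}. For the lower bound, suppose first that $s\ge4k$. A constant number of repetitions raises the success probability to at least $2^{-1/2560}$. By Theorem~\ref{thm:sdpt} with $m=1$, the repeated protocol has cost at least $s/(2560k)$.

If $s<4k$, it is enough to show that one bit is needed. This holds because both answers occur under the promise: take all sets empty, or all sets equal to $\{1\}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:product}]
Take $p_j=n^{-1/k}$ and $r_j=r:=\lfloor n^{1/k}/k\rfloor+1$ for all $j$. Then $q=1/n$, $\lambda=1$, and Lemma~\ref{lem:disj} applies. Consider a deterministic protocol of cost $c$ and error at most $1/24$, and let $\mathcal G$ be the set of inputs on which it is correct. Theorem~\ref{thm:box} and Claim~\ref{claim:reward} give $2^{c/r}\ge\E_\pi[w\one_{\mathcal G}]\ge2^{1/16}$. Hence $c\ge r/16\ge n^{1/k}/(16k)$.
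\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
We may assume that the $c_j$ are integers. Repeat the protocol $K$ times, where the absolute constant $K$ is large enough to reduce the error to $1/24$. Put
\[
r_j=17Kkc_j,\qquad p_j=\frac1{kr_j},\qquad N=\prod_{j=1}^kkr_j=(17Kk^2)^k\prod_{j=1}^kc_j .
\]
Suppose that $n\ge N$, and use the universe $[N]$. Then $\lambda=1$ and Lemma~\ref{lem:disj} applies. Fix the coins so that the error under $\pi$ is at most $1/24$. By Claim~\ref{claim:reward}, the expected reward is at least $2^{1/16}$. But Theorem~\ref{thm:box} applies with $\kappa=\sum_jKc_j/r_j=1/17$, a contradiction. Thus $n<N$.
\end{proof}

\subsection{The box-norm bound}\label{sec:box}
The key to Theorem~\ref{thm:box} is the following inequality. Splitting a function along an arbitrary set would give only the triangle inequality for the norm. Splitting along a cylinder gives the triangle inequality for its $r_j$-th power.

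\begin{lemma}[Splitting along a cylinder]\label{lem:split}
Let $E$ be a cylinder in direction $j$. For every $\psi:\Omega\to[0,\infty)$,
\[
\bn\psi^{r_j}\le\bn{\psi\one_E}^{r_j}+\bn{\psi\one_{\Omega\setminus E}}^{r_j}.
\]
\end{lemma}

\begin{proof}
Write $\psi^{(1)}=\psi\one_E$ and $\psi^{(0)}=\psi\one_{\Omega\setminus E}$. A \emph{line} is a set of $r_j$ cells that agree outside coordinate $j$. The family $\mathcal L$ of lines partitions $\mathcal A$, and $|\mathcal L|=T/r_j$.

Since $E$ does not depend on coordinate $j$, the inputs $x_a$ on a line are either all in $E$ or all outside $E$. So for every line $\ell$ and every outcome of the sampling,
\[
\prod_{a\in\ell}\psi(x_a)=\prod_{a\in\ell}\psi^{(0)}(x_a)+\prod_{a\in\ell}\psi^{(1)}(x_a).
\]
Multiply these identities over all lines, expand, and apply Claim~\ref{claim:holder} to each term:
\begin{align*}
\bn\psi^T
&=\sum_{\chi:\mathcal L\to\{0,1\}}\E\prod_{\ell\in\mathcal L}\prod_{a\in\ell}\psi^{(\chi(\ell))}(x_a)\\
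&\le\sum_{\chi:\mathcal L\to\{0,1\}}\prod_{\ell\in\mathcal L}\bn{\psi^{(\chi(\ell))}}^{r_j}
=\Big(\bn{\psi^{(0)}}^{r_j}+\bn{\psi^{(1)}}^{r_j}\Big)^{T/r_j}.
\end{align*}
Raising both sides to the power $r_j/T$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Define $\psi(x)=\psi_{\Pi(x)}(x)$. For a node $v$ of the protocol tree, let $C_v$ be the set of inputs that reach $v$.

Suppose that player $j$ speaks at $v$, using the cylinder $E$. The two children of $v$ correspond to $C_v\cap E$ and $C_v\setminus E$. By Lemma~\ref{lem:split} applied to $\psi\one_{C_v}$, some child $v'$ satisfies
\[
\bn{\psi\one_{C_v}}\le2^{1/r_j}\bn{\psi\one_{C_{v'}}}.
\]
Start at the root and always move to such a child. We reach a leaf $z$ with $\bn\psi\le2^\kappa\bn{\psi\one_{C_z}}$.

Let $o$ be the output at $z$. Then $\psi\one_{C_z}=\psi_o\one_{C_z}\le\psi_o$ pointwise. By Claim~\ref{claim:holder} and monotonicity,
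\[
\E_\pi[\psi]\le\bn\psi\le2^\kappa\bn{\psi_o}\le2^\kappa.\qedhere
\]
\end{proof}

\subsection{The box norm of disjointness}\label{sec:disj}

\begin{proof}[Proof of Lemma~\ref{lem:disj}]
Let $X_{j,b}$, for $j\in[k]$ and $b\in[r_j]$, be the sets of the random array. Put $U_j=\bigcup_bX_{j,b}$. An element is common to the $k$ sets of some cell exactly when it lies in every $U_j$. Hence
\[
\bn{\DISJ_{n,k}}^T=\Pr[U_1\cap\dots\cap U_k=\emptyset].
\]
The first two terms of inclusion--exclusion give $1-(1-p)^r\ge rp\,\big(1-(r-1)p/2\big)$. So for each $i\in[n]$,
\[
\Pr[i\in U_1\cap\dots\cap U_k]
\ge\prod_{j=1}^kr_jp_j\left(1-\frac{(r_j-1)p_j}2\right)
\ge Tq\left(1-\frac12\sum_{j=1}^k(r_j-1)p_j\right)\ge\frac{Tq}2 .
\]
These events are independent for different $i$. Therefore $\bn{\DISJ_{n,k}}^T\le(1-Tq/2)^n\le e^{-\lambda T/2}$.
\end{proof}

\section{Protocol for product distributions}\label{sec:product}
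We now prove the upper bound in Theorem~\ref{thm:product}. Fix a product distribution $\mu_1\times\dots\times\mu_k$, and put
\[
t=\lceil n^{1/3}\rceil,\qquad\eta=\frac\epsilon{2k},\qquad L=\lceil2t\ln n\rceil .
\]
Elements that are unlikely to occur in any of the sets are easy to handle, since few of them lie in two independent sets. For the likely elements we use public samples that avoid a player's candidates, an idea from the two-party protocol of~\cite{BFS86}. Sampling alone leaves about $n/t$ elements of a set undecided. We gain a second factor of $t$ by first conditioning each set to reduce its internal correlations, in the spirit of correlation rounding~\cite{RT12}.

\begin{definition}[Stable distribution]
Let $\nu$ be a distribution on subsets $X\subseteq[n]$, with marginals $\nu_i=\Pr_\nu[i\in X]$. An element $i$ is \emph{heavy} if $\nu_i\ge1/t$. An event $\mathcal E$ \emph{depresses} a heavy element $i$ if $\Pr_\nu[i\in X\mid\mathcal E]\le\nu_i/2$. We call $\nu$ \emph{stable} if every event of probability at least $\eta$ depresses at most $n/t$ heavy elements.
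\end{definition}

\begin{lemma}[Stabilization]\label{lem:stable}
For every distribution of a set $X\subseteq[n]$, there is a tree of yes/no questions about $X$ such that the conditional distribution at each leaf is stable. Its expected depth is at most $27t\ln(1+t)/\eta$.
\end{lemma}

The proof is in Appendix~\ref{app:proofs}. In Protocol~\ref{prot:product}, player $j+1$ means player $1$ when $j=k$. This player sees $X_j$.

\begin{algorithm}[H]
\caption{Protocol for a product distribution}\label{prot:product}
\begin{algorithmic}[1]
\State For each $j$, player $j+1$ answers the questions of Lemma~\ref{lem:stable} about $X_j$. Let $\nu^j$ be the resulting stable distribution, and let $H_j$ be its set of heavy elements.
\For{$j=1,\ldots,k$}
  \State Player $j$ computes the event $\mathcal E_j=\{X:X\cap W_j=\emptyset\}$ and announces whether $\nu^j(\mathcal E_j)<\eta$. If so, the protocol stops with the answer ``intersecting''.
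  \State The players read public independent samples from $\nu^j$. For each one, player $j$ announces whether it lies in $\mathcal E_j$, until $L$ samples are accepted. Let $S_j$ be the union of these $L$ sets.
  \State Player $j+1$ lists $R_j=(X_j\cap H_j)\setminus S_j$. Player $j$ announces whether $R_j$ meets $W_j$.
\EndFor
\State Player 1 lists $R_0=W_1\setminus\bigcup_jH_j$. Player 2 announces whether $R_0$ meets $X_1$.
\State The answer is ``intersecting'' if any of these $k+1$ checks succeeded, and ``disjoint'' otherwise.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:product}]
Each question in the first line concerns a single set. So, conditioned on the answers, the sets are independent and $X_j\sim\nu^j$. In Steps 1 and 2 we condition on these answers.

\paragraph{Step 1. Bound the error.}
Every successful check exhibits an element of $W$. Conversely, suppose that the protocol does not stop early, and let $i\in W$. If $i\in H_j$ for some $j$, then $i\in R_j$, because $S_j\cap W_j=\emptyset$. Otherwise $i\in R_0$. In both cases some check succeeds.

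Thus an error can occur only when $W=\emptyset$ and $\nu^j(\mathcal E_j)<\eta$ for some $j$. The event $\mathcal E_j$ is determined by the sets other than $X_j$, and $W=\emptyset$ is equivalent to $X_j\in\mathcal E_j$. Hence the error probability is at most $k\eta=\epsilon/2$.

\paragraph{Step 2. Bound the lengths of the lists.}
Fix $j$. Condition on the sets other than $X_j$, assume that $\nu^j(\mathcal E_j)\ge\eta$, and condition on $W=\emptyset$. Then $X_j$ and the $L$ accepted samples are independent with distribution $\nu^j(\,\cdot\mid\mathcal E_j)$. Let $a_i$ be the probability that a set from this distribution contains $i$. We have
\[
\E|R_j|=\sum_{i\in H_j}a_i(1-a_i)^L .
\]
If $\mathcal E_j$ does not depress $i$, then $a_i>1/(2t)$, and the corresponding term is at most $e^{-L/(2t)}\le1/n$. By stability there are at most $n/t$ other terms, and each is at most $1/L\le1/t$. Therefore $\E|R_j|\le1+n/t^2\le1+t$.

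An element outside $\bigcup_jH_j$ lies in each set with probability less than $1/t$. By independence and $k\ge3$, we get $\E|R_0|\le n/t^{k-1}\le t$.

\paragraph{Step 3. Truncate the protocol.}
For each $j$, the questions cost $O(t\log n/\eta)$ bits in expectation, and the samples cost at most $L/\eta$ bits in expectation. A list $R$ costs $O((|R|+1)\log n)$ bits. If $Z$ is the total number of bits sent, then Step~2 gives
\[
\E\big[Z\cdot\one[W=\emptyset]\big]\le B\qquad\text{for some }B=O(kt\log n/\eta).
\]
Stop the protocol after $\lceil2B/\epsilon\rceil$ bits and answer ``intersecting''. This can cause an error only when $W=\emptyset$. By Markov's inequality it adds at most $\epsilon/2$ to the error probability. Fixing the public coins gives a deterministic protocol with error at most $\epsilon$ and cost $O(k^2\epsilon^{-2}n^{1/3}\log n)$.
\end{proof}

\section*{AI Declaration}
This manuscript, including its results and proofs, was produced by an AI system.

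\appendix
\section{Additional Proofs}\label{app:proofs}

\begin{proof}[Proof of Claim~\ref{claim:holder}]
For a family $\Psi=(\psi_a)_{a\in\mathcal A}$, write $\Lambda(\Psi)=\E\prod_a\psi_a(x_a)$. Fix a direction $j$. For $b\in[r_j]$, let $\Psi^{j,b}$ be the family whose function at the cell $a$ is $\psi_{a'}$, where $a'$ is obtained from $a$ by setting coordinate $j$ to $b$.

Condition on all samples $x_{l,\cdot}$ with $l\ne j$, and put
\[
G_b=\E_{x_{j,b}}\prod_{a:\,a_j=b}\psi_a(x_a).
\]
The samples $x_{j,1},\ldots,x_{j,r_j}$ are independent and identically distributed. Hence $\Lambda(\Psi)=\E\prod_bG_b$ and $\Lambda(\Psi^{j,b})=\E[G_b^{r_j}]$. The ordinary H\"older inequality gives
\[
\Lambda(\Psi)\le\prod_{b=1}^{r_j}\Lambda(\Psi^{j,b})^{1/r_j}.
\]
Apply this for $j=1,\ldots,k$ in turn. The result is a product of $T$ factors, one for each $a\in\mathcal A$, each with exponent $1/T$. In the factor indexed by $a$, every cell carries the function $\psi_a$. That factor is therefore $\bn{\psi_a}$, which proves the inequality.

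For the last assertion, place $\psi$ at one cell and the constant function $1$ at all other cells.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
If the current distribution $\nu$ is not stable, choose an event $\mathcal E$ of probability at least $\eta$ that depresses more than $n/t$ heavy elements. Ask whether $X\in\mathcal E$, and continue with the conditional distribution $\nu'$. Such an event has probability less than $1$, so both answers shrink the support. Hence the tree is finite.

Consider the potential
\[
\Phi(\nu)=\sum_{i=1}^n\ln(1+t\nu_i)\in[0,\,n\ln(1+t)].
\]
For one question, put $u_i=(1+t\nu'_i)/(1+t\nu_i)$. Averaging over the answer gives $\E[u_i]=1$, so
\[
\E[\ln u_i]=\E[\ln u_i-u_i+1].
\]
The function $u\mapsto\ln u-u+1$ is nonpositive, and it is increasing on $(0,1]$. In particular $\E[\ln u_i]\le0$ for every $i$.

Suppose that $\mathcal E$ depresses the heavy element $i$. Since $t\nu_i\ge1$, on the event $\mathcal E$ we have
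\[
u_i\le\frac{1+t\nu_i/2}{1+t\nu_i}\le\frac34 .
\]
Therefore $\E[\ln u_i]\le\eta\big(\ln\frac34+\frac14\big)\le-\eta/27$. Each question thus lowers the expected potential by at least $\eta n/(27t)$. Summing over the nodes of the tree, weighted by their probabilities, bounds the expected depth by $27t\ln(1+t)/\eta$.
\end{proof}

\end{document}
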